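\documentclass[12pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb,amscd}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Pro}{{\mathbb P}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\fq}{{\mathfrak q}}
\newcommand{\fr}{{\mathfrak r}}
\newcommand{\ft}{{\mathfrak t}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{intro-thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
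\newtheorem{definition}[thm]{Definition}

\begin{document}
\title[Nonabelian localization for arbitrary stabilizers]{Nonabelian localization for arbitrary stabilizers and localizing invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an explicit localization formula for a linear algebraic group acting on a smooth algebraic space over any field. The stabilizers are arbitrary, the coefficients are integral, and no completion is taken. The formula holds in $K$-theory at every prime of the representation ring, and for every finitary localizing invariant at the primes with smooth support. For complex $K$-groups and actions with finite stabilizer it is the formula of Edidin and Graham \cite{EG1}.

We deduce nonabelian localization for perfect complexes on singular schemes in characteristic zero, and give counterexamples to three natural strengthenings.
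\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The localization theorem of Segal \cite{Seg2}, carried over to algebraic $K$-theory by Nielsen \cite{Nie} and Thomason \cite{Tho2}, recovers an equivariant class from its restriction to a fixed locus. Suppose that a complex diagonalizable group $G$ acts on a smooth space $X$, and that $\iota\colon X^h\to X$ is the fixed locus of $h\in G$. After localizing the representation ring $R(G)$ at $h$, every class $\alpha$ satisfies
\[
\alpha=\iota_*\left(\frac{\iota^*\alpha}{\lambda_{-1}(N_\iota^*)}\right).
\]

Edidin and Graham \cite[Theorem 5.1]{EG1} found the analogue for a nonabelian complex group. Let $\Psi$ be the conjugacy class of a semisimple element $h$, and let $Z$ be the centralizer of $h$. They replace $\iota$ by the projection $f$ from
\[
S_\Psi=\{(g,x)\in\Psi\times X\mid gx=x\}=G\times_ZX^h
\]
to $X$. Assuming that $G$ acts with finite stabilizer, and using complex coefficients, they prove that a class $\alpha$ supported at $\Psi$ satisfies
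\begin{equation}\label{eq.eg}
\alpha=f_*\left(\frac{(f^*\alpha)_c}{\lambda_{-1}(N_f^*)}\right).
\end{equation}
The subscript denotes projection to a certain central summand. The hypothesis on the action is needed even to state \eqref{eq.eg}: it makes $f$ proper, and it makes the central summand split off.

Later work removed this hypothesis by completing. The nonabelian completion theorem of \cite{EG2} gives a version of \eqref{eq.eg} for arbitrary complex actions, in the completion of $K$-theory at a maximal ideal of $R(G)\otimes\C$. Krishna and Nath \cite{KN} proved a version for derived completions over algebraically closed fields of characteristic zero. Over the same fields, Chen \cite{Che} treated completed Hochschild and cyclic homology for reductive groups acting on smooth varieties. There are uncompleted results of Toen \cite{Toe} and Vezzosi--Vistoli \cite{VV} for finite stabilizers. For smooth diagonalizable groups, Tabuada and Van den Bergh \cite{TV} proved the classical formula for every additive invariant. Extensions of the nonabelian theorem to other ground fields are proposed in the introductions of \cite{EG1} and \cite{EG2}, and the latter also asks about integral coefficients and arbitrary prime ideals.

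In this paper we prove such an extension, without completion, and for localizing invariants in general. Let $k$ be any field and let $R(G)$ be the integral representation ring. Every prime $\fp\subset R(G)$ is the kernel of the trace of a generalized semisimple element $h$ (Definition \ref{def.element}, Proposition \ref{prop.primes}). The role of the closure of the group generated by $h$ is played by a diagonalizable subgroup $H$, the support of $h$. For this introduction assume that $H$ is defined and split over $k$. Let $Z$ be its centralizer, let $\fq\subset R(Z)$ be the prime given by $h$, and set
\[
\Lambda=R(Z)_\fq,\qquad S_\Psi=G\times_ZX^H .
\]
Let $E$ be a localizing invariant which is finitary, that is, commutes with filtered colimits. Examples are $K$, $KH$, $HH$, $HC$ and $THH$. Write $E(G,X)$ for the homotopy groups of $E(\Perf[X/G])$.

\begin{intro-thm}
Let $G$ act on a smooth algebraic space $X$. Assume that $E=K$, or that $H$ is smooth (as it always is in characteristic zero). Then $\Lambda$ is a localization of an \'etale $R(G)$-algebra, and restriction is an isomorphism
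\[
\Lambda\otimes_{R(G)}E(G,X)\longrightarrow E(Z,X^H)_\fq .
\]
The target is canonically a direct summand of $\Lambda\otimes_{R(G)}E(G,S_\Psi)$. On this summand there is a geometrically defined pushforward $f_!$, equal to $f_*$ when $f$ is proper, and every $\alpha\in\Lambda\otimes_{R(G)}E(G,X)$ satisfies
\begin{equation}\label{eq.intro}
\alpha=f_!\left(\frac{(f^*\alpha)_c}{\lambda_{-1}(N_f^*)}\right).
\end{equation}
\end{intro-thm}

The full statement is Theorem \ref{thm.main}. It also gives a formula for every finitary $E$ when $H$ is not smooth, using the centralizer and fixed locus of $H_{\rm red}$. The extension of scalars to $\Lambda$ is forced, as the case of a point shows. It loses no information, because $\Lambda$ is faithfully flat over $R(G)_\fp$. For complex reductive groups and complex coefficients, the \'etaleness of $\Lambda$ is a case of Luna's slice theorem \cite{Lun}.

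As in \cite{EG1}, the proof passes through $Q=\GL_n$ and its flag varieties. Two further ideas are needed. The first is the construction of $f_!$. If $L$ is the common Levi factor of opposite parabolic subgroups $P$ and $P^-$, then $Q/L$ is open in $Q/P\times Q/P^-$. We show that a localized class on $Q/L\times X$ has a distinguished extension to this compactification, which can then be pushed forward. The second is a substitute for homotopy invariance. In $K$-theory one passes freely from a Borel subgroup to its maximal torus, but this fails for general $E$. We prove that a finitary localizing invariant becomes invariant under a torsor for a line bundle $\mathcal L$ once $1-[\mathcal L]$ is inverted (Theorem \ref{thm.homotopy}). In characteristic $p$ one inverts all the classes $1-[\mathcal L]^{p^r}$.

Our invariants may have coefficients in any category linear over $\Perf[X/G]$. This gives, in characteristic zero, a localization formula for perfect complexes on singular schemes (Theorem \ref{thm.singular}). One would like to drop the remaining restrictions, but Section \ref{s.examples} shows that this is impossible. The theorem above fails for general $E$ for every support which is not smooth. It fails for localizing invariants which are not finitary. Finally, the statement for singular schemes fails in characteristic $2$, already for $K_0$.

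\subsection{Conventions and notation}
The ground field $k$ is arbitrary, $\bar k$ is an algebraic closure, and $p$ is the characteristic exponent (so $p=1$ in characteristic zero). As in \cite{EG2}, algebraic spaces are separated and of finite type. Algebraic groups are smooth and affine. Diagonalizable subgroups, stabilizers and fixed loci are understood scheme-theoretically and may be nonreduced.

We write $K_*(G,X)$ for the $K$-theory of $\Perf[X/G]$, and $G_*(G,X)$ for that of equivariant coherent sheaves. The two agree if $X$ is smooth. We use freely the localization sequence, homotopy invariance and the projective bundle theorem for $G_*$ \cite{Tho1}. For a vector bundle $N$ we put $\lambda_u(N)=\sum[\bigwedge^rN]u^r$.

\section{Semisimple elements and the global stabilizer}
Here we set up versions of $h$, $\Psi$ and $S_\Psi$ which make sense over any field and with integral coefficients.

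\subsection{Semisimple elements}
The following definition repackages the notion of the support of a prime ideal \cite{Seg1,Tho2}.

\begin{definition}\label{def.element}
Let $\Omega$ be an algebraically closed field of any characteristic. A \emph{semisimple $\Omega$-element} $h$ of $G$ is a diagonalizable subgroup $H\subset G_{\bar k}$, called its \emph{support}, together with an injective homomorphism $\chi\mapsto\chi(h)$ from the character group of $H$ to $\Omega^\times$. For a representation $V=\bigoplus V_\chi$ of $H$, put
\[
\tr_h(V)=\sum_\chi\chi(h)\dim V_\chi\in\Omega .
\]
We call $h$ \emph{rational} if $H$ comes from a split diagonalizable $k$-subgroup of $G$.
\end{definition}

When $k=\Omega=\C$ these are the usual semisimple elements, and $H$ is the Zariski closure of the group generated by $h$.

Along with $h$ we always fix a closed subgroup $D\subset H$, which we also regard as an abstract split diagonalizable $k$-group. The main case is $D=H$. Note that $D$ is smooth if and only if $\chi^{p^r}\neq1$ for all characters $\chi\ne1$ of $D$ and all $r\geq0$. In particular $H_{\rm red}$ is smooth.

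\subsection{The global stabilizer}\label{ss.stab}
Let $Q=\GL_n$, with diagonal torus $T$ and upper triangular Borel subgroup $B$. We say that a pair $(h,D)$ for $Q$ is \emph{standard} if $H\subset T$ and equal weights of $D$ on $k^n$ are adjacent. Then $H$ and $D$ are defined over $k$, and the centralizer $L$ of $D$ is a group of block diagonal matrices. Every pair is $Q(\bar k)$-conjugate to a standard one.

A homomorphism $D\to Q$ is a grading of the standard representation by characters of $D$. Hence, for a standard pair, the map $aL\mapsto(d\mapsto ada^{-1})$ identifies $Q/L$ with an open and closed subscheme of $\Hom(D,Q)$. Let $G\subset Q$ be an algebraic subgroup and $X$ a $G$-space. Then $\Hom(D,G)$ is closed in $\Hom(D,Q)$. Put
\[
\Theta=Q/L\cap\Hom(D,G),\qquad
S_\Theta=\{(\gamma,x)\in\Theta\times X\mid\gamma(D)\text{ fixes }x\},
\]
and let $i\colon S_\Theta\to Q/L\times X$ be the inclusion.

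Let $G\times L$ act on $Q\times X$ by $(g,l)(a,x)=(gal^{-1},gx)$, and let $Y$ be the $L$-space $G\backslash(Q\times X)$.

\begin{lemma}\label{lem.stab}
(a) The inclusion $[S_\Theta/G]\to[(Q/L\times X)/G]$ is isomorphic, over $BL$, to $[Y^D/L]\to[Y/L]$. If $X$ is smooth, then $i$ is a closed embedding of smooth spaces. In particular $\Theta$ is smooth.

(b) $\Theta_{\bar k}$ is a finite disjoint union of open $G_{\bar k}$-orbits.
\end{lemma}

\begin{proof}
(a) Both ambient stacks are the quotient of $Q\times X$ by $G\times L$. Let $(a,x)$ be a point of $Q\times X$ with values in a scheme $U$. Its image in $Y$ is fixed by $D$ if and only if, for all $U'\to U$ and $d\in D(U')$, there is $g\in G(U')$ with $(ad,x)=(ga,gx)$. This forces $g=ada^{-1}$. So $Y^D$ and $S_\Theta$ have the same inverse image in $Q\times X$. If $X$ is smooth then so is $Y$, and so is $Y^D$ by \cite[Proposition 3.1]{Tho2} applied over $\bar k$.

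(b) Work over $\bar k$, with $X$ a point. Let $y=Ga\in Y^D$. The map $Q\to Y$, $b\mapsto Gab$, is smooth, and it is $D$-equivariant for the conjugation action on $Q$. Taking $D$-invariants in the surjection $\Lie Q\to T_yY$, we see that $\Lie L\to T_y(Y^D)$ is onto. Thus the $L$-orbits in $Y^D$ are open. They correspond to the $G$-orbits in $\Theta$.
\end{proof}

Now let $(h,D)$ be a pair for $G$. Choose an embedding $G\subset Q$ and a standard pair conjugate to $(h,D)$. The inclusion of $D$ in $G_{\bar k}$ is a point $\gamma\in\Theta(\bar k)$.

\begin{definition}\label{def.class}
The \emph{conjugacy class} $\Psi$ is the smallest $G$-stable open and closed subscheme of $\Hom(D,G)$ containing $\gamma$. We let $S_\Psi$ be the part of $S_\Theta$ lying over $\Psi$, and put $R(\Psi)=K_0(G,\Psi)$. Taking the trace of $h$ on the fiber at $\gamma$ gives a ring homomorphism $\tr_h\colon R(\Psi)\to\Omega$. We denote its kernel by $\fq$ and the inverse image of $\fq$ in $R(G)$ by $\fp$, and set $\Lambda=R(\Psi)_\fq$.
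\end{definition}

None of these objects depends on the embedding. By Lemma \ref{lem.stab}, $\Psi_{\bar k}$ is the union of the Galois conjugates of the orbit of $\gamma$. If $h$ is rational and $Z$ is the centralizer of $D$ in $G$, then
\[
\Psi=G/Z,\qquad R(\Psi)=R(Z),\qquad [S_\Psi/G]=[X^D/Z].
\]

\subsection{Diagonal idempotents}
Let $R\to A\to A'$ be maps of commutative rings, and let $\mu\colon A'\otimes_RA\to A'$ be multiplication. We call $e\in A'\otimes_RA$ a \emph{diagonal idempotent} if $\mu(e)=1$ and $e\cdot\ker\mu=0$. Such an element is idempotent and unique, and $1-e$ generates $\ker\mu$. Therefore, for every $A$-module $M$, the natural map is an isomorphism
\begin{equation}\label{eq.summand}
e\,(A'\otimes_RM)\simeq A'\otimes_AM .
\end{equation}

\section{Localizing invariants}
This section recalls the formal properties of localizing invariants and proves our substitute for homotopy invariance. We fix a smooth $G$-space $X$.

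\subsection{Basic facts and notation}
Consider the small idempotent complete stable $\infty$-categories which are modules over $\Perf[X/G]$. A \emph{localizing invariant over $[X/G]$} is a functor $E$ from these to spectra which takes exact sequences (Verdier sequences up to idempotent completion) to fiber sequences. It is \emph{finitary} if it preserves filtered colimits. See \cite{BGT} and \cite[Section 5]{HSS}. A finitary localizing invariant of $k$-linear categories gives an example by forgetting the module structure. If $E$ is an example and $\mathcal C$ is any module, then $E(\mathcal C\otimes_{\Perf[X/G]}-)$ is another.

For a smooth $G$-space $V$ over $X$, put $E(G,V)=\pi_*E(\Perf[V/G])$. A fiber sequence of linear functors $\Phi'\to\Phi\to\Phi''$ gives $E(\Phi)=E(\Phi')+E(\Phi'')$. Thus $E(G,V)$ is a module over $K_0(G,V)$. There are pullbacks and proper pushforwards. They satisfy the projection formula and flat base change, because the underlying functors do.

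If $\rho\colon\Pro(N)\to V$ is the bundle of lines in an equivariant vector bundle of rank $r$, then
\begin{equation}\label{eq.pb}
E(G,\Pro(N))=\bigoplus_{a=0}^{r-1}[\Oh(-a)]\,\rho^*E(G,V)\simeq E(G,V)^{r}.
\end{equation}
This follows from the usual semiorthogonal decomposition, proved for stacks in \cite{BS}. The self-intersection formula is also well known (compare \cite{TV}); we give the argument to show that it respects the module structure.

\begin{lemma}\label{lem.self}
If $i\colon V'\to V$ is a closed embedding of smooth $G$-spaces over $X$, then $i^*i_*$ is multiplication by $\lambda_{-1}(N_i^*)$ on $E(G,V')$.
\end{lemma}

\begin{proof}
Let $p_1,p_2$ be the projections from the derived fiber product of $[V'/G]$ with itself over $[V/G]$. Then $i^*i_*=p_{2*}p_1^*$. The structure sheaf $\Oh$ of the fiber product has homotopy sheaves $\bigwedge^rN_i^*$. The functors $p_{2*}(\tau_{\leq r}\Oh\otimes p_1^*(-))$ are linear over $\Perf[V/G]$, and form a finite tower with layers $\bigwedge^rN_i^*[r]\otimes(-)$. In particular they preserve perfect complexes, and additivity gives the formula.
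\end{proof}

\subsection{Flag bundles}
Suppose $G\subset Q$, and let $L\subset Q$ be a block diagonal subgroup. Let $P=LB$, let $P^-$ be the opposite parabolic subgroup, and put $B_L=B\cap L$. We identify the rings $K_0(Q,-)$ of $Q/B$ and $Q/B_L$ with $R(T)$, and those of $Q/L$, $Q/P$ and $Q/P^-$ with $R(L)$. Recall that $R(T)$ is finite and free over both $R(Q)$ and $R(L)$. In $K$-theory the next lemma is a case of a theorem of Merkurjev; see \cite[Section 2.1]{EG2}.

\begin{lemma}\label{lem.flags}
For a smooth $G$-space $V$ over $X$, pullback gives isomorphisms
\begin{align*}
R(T)\otimes_{R(Q)}E(G,V)&\simeq E(G,Q/B\times V),\\
R(T)\otimes_{R(L)}E(G,Q/L\times V)&\simeq E(G,Q/B_L\times V),\\
R(L)\otimes_{R(Q)}E(G,V)&\simeq E(G,Q/P\times V).
\end{align*}
The last also holds with $P^-$ in place of $P$.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_n$ be the standard characters of $T$. The monomials $\prod x_s^{a_s}$ with $0\leq a_s\leq n-s$ form a basis of $R(T)$ over $R(Q)$. The same monomials arise by applying \eqref{eq.pb} to the tower of projective bundles $Q/B\times V\to V$. This gives the first isomorphism.

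The maps $Q/B_L\to Q/L$ and $Q/B\to Q/P$ are fiber products of complete flag bundles, one for each block of $L$. So the same argument gives the second isomorphism, and also
\[
R(T)\otimes_{R(L)}E(G,Q/P\times V)\simeq E(G,Q/B\times V).
\]
Hence the third map becomes an isomorphism after the faithfully flat extension $R(L)\to R(T)$. The case of $P^-$ is symmetric.
\end{proof}

\subsection{Homotopy invariance after localization}

\begin{thm}\label{thm.homotopy}
Let $E$ be a finitary localizing invariant over $[X/G]$, and let $V$ be a smooth $G$-space over $X$. Let $V'\to V$ be an equivariant torsor under an equivariant line bundle $\mathcal L$. Then the pullback $E(G,V)\to E(G,V')$ is an isomorphism after inverting the elements $1-[\mathcal L]^{p^r}$, $r\geq0$.
\end{thm}

Write $\ell=[\mathcal L]$, and let $\Sigma$ be the multiplicative set generated by the $1-\ell^{p^r}$. The torsor corresponds to an extension $0\to\mathcal L\to N\to\Oh\to0$ on $\mathcal V=[V/G]$. Let $\rho\colon\mathcal P=\Pro(N)\to\mathcal V$ be the projective bundle, and let $\sigma$ be the section given by $\mathcal L$. The complement of this section is $[V'/G]$. Its ideal is $I=\Oh(-1)$, and $\sigma^*I=\mathcal L$. Let $\mathcal V_m\subset\mathcal P$ be the closed substack defined by $I^m$, and let $K^0(\mathcal V_m)$ be its Grothendieck ring of vector bundles.

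On $\mathcal V_m$ the bundles $I$ and $\rho^*\mathcal L$ need not have the same class (see Example \ref{ex.finitary}). The key step is the following lemma, which controls the discrepancy.

\begin{lemma}\label{lem.unit}
For every $m\geq1$, the class $1-[I|_{\mathcal V_m}]$ is a unit in $\Sigma^{-1}K^0(\mathcal V_m)$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the kernel of $\sigma^*\colon\Pic(\mathcal V_m)\to\Pic(\mathcal V)$, and let $\phi$ be a ring homomorphism from $K^0(\mathcal V_m)$ to a field. We claim that $\phi(\Pi)$ is a finite group whose order is a power of $p$.

Let $M\in\Pi$, and write $\rho$ also for the finite map $\mathcal V_m\to\mathcal V$. The sheaf $\rho_*M$ is filtered by the subsheaves $\rho_*(I^aM)$, with successive quotients $\mathcal L^a$ for $0\leq a<m$. In particular it is a vector bundle. Since $\rho$ is finite, the evaluation map $\rho^*\rho_*M\otimes M^{-1}\to\Oh$ is surjective, so its Koszul complex is exact. This gives
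\[
\prod_{a=0}^{m-1}\left(1-\ell^a[M]^{-1}\right)=0\quad\text{in }K^0(\mathcal V_m).
\]
Therefore $\phi(\Pi)\subset\{1,\phi(\ell),\dots,\phi(\ell)^{m-1}\}$, and $\phi(\Pi)$ is finite.

On the other hand, let $J\subset\Oh_{\mathcal V_m}$ be the nilpotent ideal of the section. Then $\Pi$ is a quotient of $H^1(\mathcal V_m,1+J)$. If the integer $d$ is invertible in $k$, raising to the $d$-th power is an automorphism of the sheaf $1+J$. So the finite group $\phi(\Pi)$ is $d$-divisible for all such $d$. The claim follows.

Now $M=I|_{\mathcal V_m}\otimes\rho^*\mathcal L^{-1}$ lies in $\Pi$. If $\phi([I|_{\mathcal V_m}])=1$, then $\phi(\ell)=\phi(M)^{-1}$, so $\phi(1-\ell^{p^r})=0$ for some $r$. Thus every prime ideal containing $1-[I|_{\mathcal V_m}]$ meets $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.homotopy}]
Write $E_*=\pi_*E$ and $x=[I]$. Let $\mathcal T\subset\Perf(\mathcal P)$ be the subcategory of complexes supported on the section.

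\emph{Step 1: $1-x$ acts invertibly on $\Sigma^{-1}E_*(\mathcal T)$.}
Our stacks are Noetherian with affine diagonal, so $D^b(\coh)$ is the category of complexes with bounded coherent cohomology \cite[Section 2]{AB}. On a smooth stack it equals $\Perf$. Let $\mathcal A\subset\coh\mathcal P$ be the Serre subcategory of sheaves supported on the section; the quotient is $\coh[V'/G]$. If $M'\subset M$ are coherent and $M'\in\mathcal A$, then $M'$ embeds in $M/I^mM$ for large $m$, by the Artin--Rees lemma. By \cite[Section 1.15]{Kel} this implies that $\mathcal T=D^b(\mathcal A)$ and that
\begin{equation}\label{eq.verdier}
\mathcal T\longrightarrow\Perf(\mathcal P)\longrightarrow\Perf[V'/G]
\end{equation}
is exact.

The category $\mathcal A$ is the increasing union of the abelian subcategories $\coh\mathcal V_m$. An object, a morphism or an equality of morphisms in a bounded derived category involves only finitely many sheaves. Hence
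\[
\mathcal T=\colim_m D^b(\coh\mathcal V_m).
\]
The functors in this colimit are pushforwards, so they are linear over $\Perf(\mathcal P)$. Since $E$ is finitary, $E_*(\mathcal T)$ is the colimit of the groups $E_*(D^b(\coh\mathcal V_m))$, compatibly with the actions of $x$ and $\ell$. The $m$-th group is a module over $K^0(\mathcal V_m)$, so Lemma \ref{lem.unit} applies.

\emph{Step 2: conclusion.}
On $\mathcal T$ there is a fiber sequence of linear functors $I\otimes(-)\to\mathrm{id}\to\sigma_*\sigma^*$. Thus $1-x=\sigma_*\sigma^*$ on $E_*(\mathcal T)$. By Step 1,
\[
\sigma_*\colon\Sigma^{-1}E(G,V)\longrightarrow\Sigma^{-1}E_*(\mathcal T)
\]
is surjective. Its composite with the map to $\Sigma^{-1}E_*(\Perf\mathcal P)$ is $(1-x)\rho^*$. By \eqref{eq.pb}, this composite is injective, and $\rho^*$ is an isomorphism onto a complement of its image. It follows that $\Sigma^{-1}E_*(\mathcal T)$ injects into $\Sigma^{-1}E_*(\Perf\mathcal P)$, and that $\rho^*$ identifies $\Sigma^{-1}E(G,V)$ with the cokernel. By the long exact sequence of \eqref{eq.verdier}, the cokernel is $\Sigma^{-1}E(G,V')$.
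\end{proof}

\section{Localization relative to the general linear group}\label{s.gl}
Throughout this section $G\subset Q$, the $G$-space $X$ is smooth, and $(h,D)$ is a standard pair for $Q$, with $L$, $\Theta$ and $Y$ as in Section \ref{ss.stab}. We let $E$ be a finitary localizing invariant over $[X/G]$, and \emph{assume that $D$ is smooth or that $E=K$}.

Let $\ft\subset R(T)$ and $\fr\subset R(L)$ be the kernels of $\tr_h$, and put $\Lambda_0=R(L)_\fr$. The local homomorphism $\Lambda_0\to R(T)_\ft$ is flat, hence faithfully flat. Let $\chi$ be a root of $Q$ which is not a root of $L$. Then $\chi$ is nontrivial on $D$, hence on $H$, so
\begin{equation}\label{eq.roots}
\chi(h)\neq1,\quad\text{and}\quad \chi(h)^{p^r}\neq1\text{ for all $r$ if $D$ is smooth.}
\end{equation}
In particular $\delta=\lambda_{-1}((\Lie Q/\Lie L)^*)$ is a unit in $\Lambda_0$.

\subsection{Restriction to a Levi subgroup}
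Let $\eta\colon Q/L\times X\to X$ be the projection.

\begin{prop}\label{prop.levi}
The map $\eta^*\colon\Lambda_0\otimes_{R(Q)}E(G,X)\to E(G,Q/L\times X)_\fr$ is an isomorphism.
\end{prop}

\begin{proof}
We may extend scalars to $R(T)_\ft$. By Lemma \ref{lem.flags}, the map becomes the pullback
\begin{equation}\label{eq.borel}
E(G,Q/B\times X)_\ft\longrightarrow E(G,Q/B_L\times X)_\ft .
\end{equation}
List the roots $\chi_1,\dots,\chi_N$ of the unipotent radical of $P$ in order of nondecreasing height. Let $U_s$ be the product of the root groups for $\chi_{s+1},\dots,\chi_N$. It is a normal subgroup of $B$. Put $B_s=B_LU_s$, so that $B_0=B$ and $B_N=B_L$. The group $B_{s-1}$ acts on $B_{s-1}/B_s=U_{s-1}/U_s\simeq\mathbb A^1$ by affine transformations with linear part $\chi_s$. Hence $Q/B_s\to Q/B_{s-1}$ is a $Q$-equivariant torsor under the line bundle with class $\chi_s$.

Thus \eqref{eq.borel} is a composite of pullbacks along such torsors. If $D$ is smooth, each is an isomorphism by Theorem \ref{thm.homotopy} and \eqref{eq.roots}. If $E=K$, each is an isomorphism by homotopy invariance.
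\end{proof}

\subsection{A pushforward along $Q/L$}
Let $F=Q/P\times Q/P^-$, with base point $o$. The orbit of $o$ is an open embedding $j\colon Q/L\to F$. Let $\pi\colon F\times X\to X$ be the projection, and put $A=K_0(Q,F)$. By Lemma \ref{lem.flags}, applied twice in each case, $A=R(L)\otimes_{R(Q)}R(L)$ and
\begin{equation}\label{eq.F}
\begin{aligned}
E(G,F\times X)&=A\otimes_{R(Q)}E(G,X),\\
K_0(L,F)&=R(L)\otimes_{R(Q)}A .
\end{aligned}
\end{equation}
We regard $\Lambda_0$ as an $A$-algebra through the surjection $j^*\colon A\to R(L)$. Since $L$ fixes $o$, we can define
\[
\varepsilon=\delta^{-1}o_*1\in K_0(L,F)_\fr=\Lambda_0\otimes_{R(Q)}A .
\]

\begin{prop}\label{prop.extension}
(a) The element $\varepsilon$ and its image $e_L$ in $\Lambda_0\otimes_{R(Q)}R(L)$ are diagonal idempotents. The ring $R(L)$ is \'etale over $R(Q)$ at $\fr$.

(b) Restriction gives an isomorphism
\[
j^*\colon\varepsilon\left(\Lambda_0\otimes_{R(Q)}E(G,F\times X)\right)\longrightarrow E(G,Q/L\times X)_\fr .
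\]

(c) Define $\eta_!=\pi_*\circ(j^*)^{-1}$. Then $\eta_!(\delta\,\eta^*\alpha)=\alpha$ for every $\alpha$ in $\Lambda_0\otimes_{R(Q)}E(G,X)$.
\end{prop}

\begin{proof}
(a) The multiplication map $\mu\colon\Lambda_0\otimes_{R(Q)}A\to\Lambda_0$ is $o^*$. As $T_oF=\Lie Q/\Lie L$, the self-intersection formula gives $\mu(\varepsilon)=1$. The projection formula gives $\varepsilon\beta=\delta^{-1}o_*o^*\beta$, so $\varepsilon$ kills $\ker\mu$. Both properties pass to the quotient $R(L)$ of $A$. The kernel of $\Lambda_0\otimes_{R(Q)}R(L)\to\Lambda_0$ is therefore equal to its square, which means that the module of differentials of $R(L)$ over $R(Q)$ vanishes at $\fr$. Also $R(L)$ is finite and flat over $R(Q)$, because $R(T)$ is finite and free over both. So it is \'etale at $\fr$.

(b) By \eqref{eq.summand} and \eqref{eq.F}, the map $\alpha\mapsto\varepsilon\,\pi^*\alpha$ is an isomorphism from $\Lambda_0\otimes_{R(Q)}E(G,X)$ onto the source. Since $\mu(\varepsilon)=1$, we have $j^*(\varepsilon\,\pi^*\alpha)=\eta^*\alpha$. Now apply Proposition \ref{prop.levi}.

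(c) The pushforward of $o_*1$ from $F$ to a point is $1$. By base change and the projection formula, $\eta_!\eta^*\alpha=\pi_*(\varepsilon\,\pi^*\alpha)=\delta^{-1}\alpha$.
\end{proof}

\subsection{Restriction to the global stabilizer}
The next proposition is the localization theorem for a central subgroup; compare \cite[Theorem 3.3]{EG1}. We follow \cite{TV} in deducing the statement for $E$ from one about $K_0$.

\begin{prop}\label{prop.central}
The class $\lambda_{-1}(N_i^*)$ is a unit in $K_0(G,S_\Theta)_\fr$. The map
\[
i^*\colon E(G,Q/L\times X)_\fr\longrightarrow E(G,S_\Theta)_\fr
\]
is an isomorphism, with inverse $\beta\mapsto i_*(\lambda_{-1}(N_i^*)^{-1}\beta)$.
\end{prop}

\begin{proof}
We first show that for any $L$-space $U$,
\begin{equation}\label{eq.vanish}
U^D=\emptyset\quad\Longrightarrow\quad G_*(L,U)_\fr=0 .
\end{equation}
The group $H$ is the intersection of the kernels of the characters $\chi$ of $T$ with $1-\chi\in\ft$. Thomason's theorem \cite[Th\'eor\`eme 2.1]{Tho2} says that $G_*(T,U^H)_\ft\simeq G_*(T,U)_\ft$, and here $U^H\subset U^D$ is empty. By homotopy invariance and the projective bundle theorem,
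\[
G_*(T,U)=G_*(L,L/B_L\times U)=R(T)\otimes_{R(L)}G_*(L,U).
\]
So \eqref{eq.vanish} follows by faithful flatness.

By Lemma \ref{lem.stab} we may compute $K$-theory using the $L$-equivariant embedding $Y^D\to Y$. The group $D$ has no invariants in the fibers of its normal bundle. Apply \eqref{eq.vanish} to the complement of the zero section. The localization sequence and homotopy invariance show that multiplication by $\lambda_{-1}(N_i^*)$ is bijective on $K_0(L,Y^D)_\fr$, so this class is a unit.

Next apply \eqref{eq.vanish} to $Y\setminus Y^D$. We find that $1=i_*\theta$ for some $\theta\in K_0(G,S_\Theta)_\fr$, and applying $i^*$ gives $\theta=\lambda_{-1}(N_i^*)^{-1}$. For classes in $E$, the projection formula now gives $i_*(\theta\,i^*\alpha)=\alpha$, and Lemma \ref{lem.self} gives $i^*i_*(\theta\beta)=\beta$.
\end{proof}

Let $f_\Theta=\eta\circ i\colon S_\Theta\to X$, and define $f_{\Theta!}=\eta_!\circ i_*$. The three preceding propositions combine as follows.

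\begin{cor}\label{cor.gl}
The maps $f_\Theta^*$ and $f_{\Theta!}$ are isomorphisms, in opposite directions, between $\Lambda_0\otimes_{R(Q)}E(G,X)$ and $E(G,S_\Theta)_\fr$. They are linear over $\Lambda_1=\Lambda_0\otimes_{R(Q)}R(G)$, and
\[
\alpha=f_{\Theta!}\left(\delta\,\lambda_{-1}(N_i^*)^{-1}f_\Theta^*\alpha\right).
\]
Taking $E=K$ and $X$ a point, we obtain an isomorphism of rings $\Lambda_1\simeq K_0(G,\Theta)_\fr$.
\end{cor}

\section{The nonabelian localization theorem}
Let $(h,D)$ be a pair for $G$, with $\Psi$, $\fp$, $\fq$ and $\Lambda$ as in Definition \ref{def.class}. Let $\iota\colon S_\Psi\to\Psi\times X$ be the inclusion and $f\colon S_\Psi\to X$ the projection. For $\beta\in\Lambda\otimes_{R(G)}E(G,S_\Psi)$, let $\beta_c$ denote its image in
\[
\Lambda\otimes_{R(\Psi)}E(G,S_\Psi)=E(G,S_\Psi)_\fq .
\]

\begin{thm}\label{thm.main}
Let $G$ act on a smooth algebraic space $X$, and let $E$ be a finitary localizing invariant over $[X/G]$. Assume that $D$ is smooth or that $E=K$.

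(a) The ring $\Lambda$ is a localization of an \'etale $R(G)$-algebra, and is faithfully flat over $R(G)_\fp$. There is a diagonal idempotent $e\in\Lambda\otimes_{R(G)}R(\Psi)$. Hence $\beta\mapsto\beta_c$ identifies the \emph{central summand} $e(\Lambda\otimes_{R(G)}E(G,S_\Psi))$ with $E(G,S_\Psi)_\fq$.

(b) The classes $\lambda_{-1}(N_\iota^*)$ and $\lambda_{-1}(T^*_\Psi)$ are units in $K_0(G,S_\Psi)_\fq$. Thus so is
\[
\lambda_{-1}(N_f^*):=\lambda_{-1}(N_\iota^*)/\lambda_{-1}(T_\Psi^*).
\]

(c) The map $f_{\Theta!}$ localizes to an isomorphism
\[
f_!\colon E(G,S_\Psi)_\fq\longrightarrow\Lambda\otimes_{R(G)}E(G,X),
\]
which is independent of the embedding $G\subset Q$. Every element $\alpha$ of the target satisfies
\begin{equation}\label{eq.main}
\alpha=f_!\left(\lambda_{-1}(N_f^*)^{-1}(f^*\alpha)_c\right).
\end{equation}
In particular, $\alpha\mapsto(f^*\alpha)_c$ is an isomorphism.

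(d) If $f$ is proper, then $f_!$ is the restriction of $f_*$ to the central summand.
\end{thm}

For rational $h$ the theorem can be written in terms of the fixed locus, since $[S_\Psi/G]=[X^D/Z]$ and $T_\Psi$ corresponds to $\Lie G/\Lie Z$.

\begin{cor}\label{cor.main}
Suppose in addition that $h$ is rational. Let $Z$ be the centralizer of $D$ and let $N$ be the normal bundle of $X^D$ in $X$. Then restriction is an isomorphism
\[
R(Z)_\fq\otimes_{R(G)}E(G,X)\simeq E(Z,X^D)_\fq ,
\]
and its inverse is
\[
\beta\longmapsto f_!\left(\frac{\lambda_{-1}((\Lie G/\Lie Z)^*)}{\lambda_{-1}(N^*)}\,\beta\right).
\]
\end{cor}

\subsection{Proof of Theorem \ref{thm.main}}
Choose $G\subset Q$ and a standard pair conjugate to $(h,D)$, and use the notation of Section \ref{s.gl}.

(a) The ring $R(\Psi)$ is a direct factor of $K_0(G,\Theta)$, and $\fq$ lies over $\fr\subset R(L)$. So $\Lambda$ is the localization at a prime of the ring $K_0(G,\Theta)_\fr$, which is $\Lambda_1$ by Corollary \ref{cor.gl}. By Proposition \ref{prop.extension}(a) and base change, $\Lambda_1$ is a localization of an \'etale $R(G)$-algebra. The same is then true of $\Lambda$, and the flat local homomorphism $R(G)_\fp\to\Lambda$ is faithfully flat.

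The multiplication map $\Lambda_1\otimes_{R(G)}K_0(G,\Theta)\to\Lambda_1$ is identified with the projection
\[
\Lambda_0\otimes_{R(Q)}K_0(G,\Theta)\longrightarrow\Lambda_0\otimes_{R(L)}K_0(G,\Theta),
\]
whose kernel is generated by $1-e_L$. Localize from $\Lambda_1$ to $\Lambda$ and pass to the factor $R(\Psi)$. We conclude that the image $e$ of $e_L$ in $\Lambda\otimes_{R(G)}R(\Psi)$ is a diagonal idempotent. The last assertion is \eqref{eq.summand}.

(b) Let $\nu$ be the normal bundle of $\Psi$ in $Q/L$. On $S_\Psi$ we have
\[
\lambda_{-1}(N_i^*)=\lambda_{-1}(N_\iota^*)\lambda_{-1}(\nu^*),\qquad
\delta=\lambda_{-1}(T_\Psi^*)\lambda_{-1}(\nu^*).
\]
The left sides are units after localizing at $\fr$, hence at $\fq$. So all the factors are units, and
\begin{equation}\label{eq.euler}
\lambda_{-1}(N_f^*)=\delta^{-1}\lambda_{-1}(N_i^*).
\end{equation}

(c) Apply $\Lambda\otimes_{\Lambda_1}(-)$ to Corollary \ref{cor.gl}. The two modules there become $\Lambda\otimes_{R(G)}E(G,X)$ and $E(G,S_\Psi)_\fq$. The map $f_\Theta^*$ becomes $\alpha\mapsto(f^*\alpha)_c$, and $f_{\Theta!}$ becomes $f_!$. By \eqref{eq.euler}, the formula of the corollary becomes \eqref{eq.main}. Since $\alpha\mapsto(f^*\alpha)_c$ is bijective, \eqref{eq.main} determines $f_!$, which is therefore independent of all choices.

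(d) Let $u\colon S_\Psi\to F\times X$ be the immersion obtained by restricting $j\circ i$. As $\pi\circ u=f$ is proper, $u$ is a closed embedding, and $j^*u_*=i_*$ on $E(G,S_\Psi)$. The map $u_*$ is $A$-linear, where $A$ acts on the source through $A\to R(L)\to R(\Psi)$. This homomorphism carries $\varepsilon$ to $e$. So if $\beta=e\beta$, then $u_*\beta=\varepsilon\,u_*\beta$. In other words, $u_*\beta$ is the extension of $i_*\beta_c$ given by Proposition \ref{prop.extension}(b), localized to $\Lambda$. Hence $f_!\beta_c=\pi_*u_*\beta=f_*\beta$. \qed

\subsection{Prime ideals of the representation ring}
We now check that Theorem \ref{thm.main} applies at every prime. The corresponding fact for compact groups is due to Segal \cite{Seg1}, and there are algebraic versions in \cite[Section 1]{Tho2} and \cite[Proposition 2.5]{EG1}. We include a proof valid for all $G$ and $k$.

\begin{prop}\label{prop.primes}
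Every ring homomorphism $\phi$ from $R(G)$ to an algebraically closed field $\Omega$ equals $\tr_h$ for some semisimple $\Omega$-element $h$ of $G$.
\end{prop}

\begin{proof}
Choose $G\subset Q$. Since $R(T)$ is finite and free over $R(Q)$, the homomorphism $R(Q)\to\Omega$ induced by $\phi$ extends to $t\colon R(T)\to\Omega$. Let $H\subset T$ be the intersection of the kernels of the characters $\chi$ with $t(\chi)=1$. Then $t$ is the trace of a semisimple $\Omega$-element of $Q$ with support $H$. Take $D=H$; after permuting coordinates the pair is standard.

By the last statement of Corollary \ref{cor.gl}, there is a homomorphism $\psi\colon K_0(G,\Theta)\to\Omega$ which restricts to $t$ on $R(L)$ and to $\phi$ on $R(G)$. It factors through $R(\Psi)$ for one conjugacy class $\Psi\subset\Theta$. A point of $\Psi(\bar k)$ embeds $H$ in $G_{\bar k}$, and so defines a semisimple $\Omega$-element $h$ of $G$. We show that $\psi=\tr_h$ on $R(\Psi)$.

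Equivariant coherent sheaves on $\Psi$ are locally free of constant rank, and are graded by the characters of $H$. So $R(\Psi)$ is generated by simple objects, each having a single weight. Let $M$ be one, of weight $\chi$ and rank $r$. Then $M$ is a subquotient of the bundle associated with a representation $W$ of $L$. Indeed, over $\bar k$ this holds because a representation of a closed subgroup is a subquotient of a restricted representation. It then holds over a finite extension of $k$, and over $k$ by restriction of scalars.

As $H$ is central in $L$, we may assume that $W$ has weight $\chi$. The polynomial $\psi(\lambda_u(M))$ then divides
\[
\psi(\lambda_u(W))=(1+\chi(h)u)^{\dim W}.
\]
It has constant term $1$, and it has degree $r$ because $\det M$ is invertible. So it equals $(1+\chi(h)u)^r$, and $\psi(M)=r\chi(h)=\tr_h(M)$.
\end{proof}

By faithful flatness, it follows that a class $\alpha\in E(G,X)$ is determined by its restrictions $(f^*\alpha)_c$ as $h$ varies. Here we take $D=H$ if $E=K$, and $D=H_{\rm red}$ in general.

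\begin{remark}
We explain how to recover the earlier theorems. Let $k=\Omega=\C$, $D=H$ and $E=K$. Let $\m\subset R=R(G)\otimes\C$ and $\m_h\subset R(Z)\otimes\C$ be the maximal ideals of $h$. Since $\Lambda$ is formally \'etale over $R(G)$, the map $\tr_h$ lifts uniquely to a map of $R(G)$-algebras $\Lambda\to R/\m^N$. The image of $e$ cuts out the local factor at $\m_h$ of $R/\m^N\otimes_{R(G)}R(Z)$, and this factor is $(R(Z)\otimes\C)/\m_h^N$.

Extend scalars in Theorem \ref{thm.main} along $\Lambda\to R/\m^N$. If $G$ acts with finite stabilizer, a power of $\m$ kills the $\m$-components of the complex $K$-groups (see the proof of \cite[Proposition 3.6]{EG1}). For large $N$, parts (c) and (d) then give \eqref{eq.eg}. For an arbitrary action, the inverse limit over $N$ gives the isomorphism of completions of \cite{EG2} for smooth $X$.
\end{remark}

\begin{remark}
For coherent sheaves, $f_!$ is an isomorphism
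\[
G_*(G,S_\Psi)_\fq\simeq\Lambda\otimes_{R(G)}G_*(G,X)
\]
for every $D$ and every $X$, smooth or not. Indeed, Lemma \ref{lem.flags} and Propositions \ref{prop.levi} and \ref{prop.extension} hold for $G_*$ with the proofs given for $K$, and $i_*$ is an isomorphism at $\fr$ by \eqref{eq.vanish} and the localization sequence.
\end{remark}

\section{Localization for singular schemes}
We apply Theorem \ref{thm.main} with coefficients to obtain a formula for perfect complexes on singular schemes. In this section $k$ has characteristic zero.

Let $W$ be a quasi-projective scheme with a linearized $G$-action; it may be singular or nonreduced. Let $W\to X$ be any equivariant map to a smooth quasi-projective scheme with a linearized action, and let $W_\Psi$ be the derived fiber product of $W$ and $S_\Psi$ over $X$. If $W\to X$ is an embedding, the scheme underlying $W_\Psi$ is the part of the global stabilizer of $W$ lying over $\Psi$. As before, $E(G,W)$ means $\pi_*E(\Perf[W/G])$.

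\begin{thm}\label{thm.singular}
For every finitary localizing invariant $E$ of $k$-linear categories, pullback gives an isomorphism
\[
\Lambda\otimes_{R(G)}E(G,W)\simeq E(G,W_\Psi)_\fq .
\]
Its inverse is given by \eqref{eq.main}, with $\lambda_{-1}(N_f^*)$ pulled back from $S_\Psi$. In particular, taking $X$ to be a point and $h$ rational,
\begin{equation}\label{eq.centralizer}
R(Z)_\fq\otimes_{R(G)}E(G,W)\simeq E(Z,W)_\fq .
\end{equation}
\end{thm}

\begin{proof}
We use the following results of Ben-Zvi, Francis and Nadler \cite[Section 3.3 and Theorem 4.7]{BFN}. In characteristic zero the quotient of a quasi-projective scheme by a linearized action is a perfect stack. Derived fiber products of perfect stacks are perfect, and $\Perf$ takes them to relative tensor products. Hence, for $V$ equal to $S_\Psi$, $Q/L\times X$ or $F\times X$,
\begin{equation}\label{eq.kunneth}
\Perf[W/G]\otimes_{\Perf[X/G]}\Perf[V/G]\simeq\Perf[(W\times^{\mathbf R}_XV)/G].
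\end{equation}
Now apply Theorem \ref{thm.main} to $E(\Perf[W/G]\otimes_{\Perf[X/G]}-)$.
\end{proof}

\section{Examples}\label{s.examples}
We end with the three counterexamples announced in the introduction. In each, $X$ is a point, $D=H$, and $R(G)=R(Z)$. Thus $\Lambda=R(G)_\fp$, and the question is whether restriction from $G$ to $Z$ is an isomorphism at $\fp$.

\begin{example}[The support must be smooth]
Let $p>1$. Let $H$ be any split diagonalizable group which is not smooth, and let $h$ be any embedding of its character group in $\Omega^\times$. Embed $H$ in a split torus $T$, and choose a character $\chi$ of $T$ whose restriction to $H$ has order $p$. Let $G=T\ltimes\mathbb G_a$, with $T$ acting through $\chi$. Then $Z=T$.

Let $V\subset k[G/T]=k[z]$ be the space of polynomials of degree less than $p$. Its class is $1+\chi^{-1}+\dots+\chi^{1-p}$, which lies in $\fp$ because $\chi(h)$ has order $p$. Let $\mathcal I\subset\Perf(BG)$ be the thick tensor ideal generated by $V$, and let $\mathcal C$ be the idempotent completion of $\Perf(BG)/\mathcal I$. (This is modeled on Khovanov's categorification of cyclotomic rings \cite{Kho}.) Put $E=K(\mathcal C\otimes_{\Perf(BG)}-)$.

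Representations of $T\ltimes\alpha_p\subset G$ are graded modules over $k[\partial]/(\partial^p)$, and $V$ is free of rank one. So every object of $\mathcal I$ restricts to a bounded complex of graded free modules, and its class in $R(G)=R(T)$ is divisible by $[V]$. Hence $K_0(\Perf(BG)/\mathcal I)=R(T)/([V])$. This group embeds in $K_0(\mathcal C)$, so $E(G,X)_\fp\neq0$.

On the other hand, $V$ acts as zero on $\mathcal C$, and over $T$ it has a trivial summand. Therefore $\mathcal C\otimes_{\Perf(BG)}\Perf(BT)=0$, and $E(Z,X)=0$.
\end{example}

For the other two examples, let $\Gamma$ be the group of matrices $\left(\begin{smallmatrix}y&b\\0&1\end{smallmatrix}\right)$, and let $H=T$ be its diagonal torus. Then $R(\Gamma)=R(T)=\Z[y^{\pm1}]$.

\begin{example}[The invariant must be finitary]\label{ex.finitary}
Let $k=\C$, $G=\Gamma$ and $\fp=0$, so that $Z=T$. Let $W_m=\Spec k[t]/(t^m)\subset\Pro^1$ be the infinitesimal neighborhoods of the $G$-fixed point $[1:0]$, in the coordinate $[1:t]$. The functor
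\[
E=\prod_{m\geq1}K\left(\Perf[W_m/G]\otimes_{\Perf(BG)}-\right)
\]
is a localizing invariant over $BG$. Let $\xi=(\xi_m)\in E(G,X)$, where $\xi_m=[\Oh(-1)]-y\in K_0(G,W_m)$. Projection to the first coordinate identifies $\Oh(-1)|_{W_m}$ with $y$ as a $T$-equivariant bundle. By \eqref{eq.kunneth}, $\xi$ restricts to zero in $E(Z,X)$.

The element of $G(k[t]/(t^m))$ with $y=1-t$ and $b=1$ fixes the vector $(1,t)$. Taking its trace on the fiber at $[1:t]$ gives a ring homomorphism $K_0(G,W_m)\to k[t]/(t^m)$. For nonzero $s\in\Z[y^{\pm1}]$ it sends $s\,\xi_m$ to $s(1-t)\cdot t$, which is nonzero for large $m$. So $\xi\neq0$ in $E(G,X)_\fp$, and restriction is not injective.
\end{example}

\begin{example}[Singular schemes in positive characteristic]
Let $k$ be algebraically closed of characteristic $2$. Let $G=\Gamma\times\Z/2$, so that $Z=T\times\Z/2$ and $R(G)=R(Z)=\Z[y^{\pm1}]$. Take $\fp=(2)$, whose support is the smooth group $T$. Let $V=k^2$ be the standard representation of $\Gamma$. Let $W=\Spec(k\oplus V)$, where $V$ has square zero and $\Z/2$ acts trivially. We show that \eqref{eq.centralizer} is not surjective on $K_0$. Since $W$ is affine, we may compute $K_0$ with equivariant vector bundles.

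Let $M$ be a $Z$-equivariant vector bundle on $W$, and put $\bar M=M/VM$. If $g$ generates $\Z/2$, then $d=g-1$ has square zero. Let $\mathcal H(M)$ be the homology of $d$ on $\bar M$. The exact sequence $0\to V\otimes\bar M\to M\to\bar M\to0$ gives a $T$-equivariant connecting map $\mathcal H(M)\to V\otimes\mathcal H(M)$. This makes $\mathcal H(M)$ a finite-dimensional graded module over the tensor algebra of $V^*$.

Each $v\in V$ defines a one-dimensional module $k_v$ over this algebra. For the $T$-invariant vector $w=(0,1)$, the module $k_w$ is graded. Let $n(M)\in\mathbb F_2[y^{\pm1}]$ count, modulo $2$, the graded composition factors of $\mathcal H(M)$ which are twists of $k_w$. A short exact sequence of bundles gives a periodic exact sequence of graded modules
\[
\cdots\to\mathcal H(M')\to\mathcal H(M)\to\mathcal H(M'')\to\mathcal H(M')\to\cdots ,
\]
in which each image contributes to two consecutive terms. So $n$ is additive, and defines a $\Z[y^{\pm1}]$-linear map $K_0(Z,W)_\fp\to\mathbb F_2(y)$.

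If $M$ is the structure sheaf with $g$ acting by $1+w$, then $\mathcal H(M)=k_w$ and $n(M)=1$. If instead $M$ is $G$-equivariant, the finite set of $v$ for which $k_v$ is a composition factor of $\mathcal H(M)$ is stable under $\Gamma(k)$. It cannot contain $w$, whose orbit is infinite. Thus $n$ is nonzero, but vanishes on the image of $K_0(G,W)_\fp$.
\end{example}

\end{document}
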